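# Ihara's lemma for definite unitary groups without a banality hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Clozel–Harris–Taylor form of Ihara's lemma, in every rank, at every split place $v\nmid\ell$ where the residual Galois representation is unramified. We assume large image, minimal level away from $v$, and one supercuspidal place. There is no condition on the local field, on $q_v$ modulo $\ell$, or on the Frobenius eigenvalues. We also prove mod $\ell$ multiplicity one and identify the integral space of automorphic forms with the Emerton–Helm family.

## 1. Introduction

Let $F/F^+$ be a CM extension unramified at all finite places. Let $n\ge2$ and let $G=\{g:{}^tg^cg=1\}$ be the definite unitary group in $n$ variables. At a split place $u$ we identify $G(F_u^+)$ with $\mathrm{GL}_n(F_u)$. Let $\ell>2n+2$ be a prime unramified in $F$, all of whose places in $F^+$ split in $F$. Let $E/\mathbb Q_\ell$ be a sufficiently large finite extension, with integers $O$, uniformizer $\lambda$ and residue field $k$.

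Fix a finite set $\Sigma$ of split places and a further split place $v$, none dividing $\ell$. Let $q$ be the order of the residue field at $v$. Let $U^v=\prod_{u\ne v}U_u$, with $U_u=G(O_{F_u^+})$ for $u\notin\Sigma$. Write $\mathcal A(U^v,C)$ for the locally constant $C$-valued functions on $G(F^+)\backslash G(\mathbb A^\infty_{F^+})/U^v$.

Let $\mathfrak m$ be a maximal ideal of the spherical Hecke algebra at the remaining split places prime to $\ell$, with $\mathcal A(U^v,O)_{\mathfrak m}\neq0$. Let $\mathbb T$ be the image of the Hecke algebra on this space, and $\bar\rho:G_F\to \mathrm{GL}_n(k)$ the associated representation. We use three hypotheses.

* **(H1)** $\bar\rho|_{G_{F(\zeta_\ell)}}$ is absolutely irreducible, and $\bar\rho$ is unramified at $v$.
* **(H2)** For $u\in\Sigma$ we have $H^0(F_u,\mathrm{ad}\,\bar\rho(1))=0$. All lifts of $\bar\rho|_{G_{F_u}}$ then have the same conductor, and $U_u$ is the newvector group of that conductor.
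* **(H3)** $\bar\rho|_{G_{F_w}}$ is absolutely irreducible for some $w\in\Sigma$ with $w\nmid2$. Moreover $\mathrm{ad}^0\bar\rho$ and all $\wedge^r\bar\rho$ are absolutely irreducible on $G_{F'}$, where $F'$ is the Galois closure of $F/\mathbb Q$.

The last condition holds if $\bar\rho(G_{F'})\supset \mathrm{SL}_n(\mathbb F_\ell)$.

**Theorem A.** *Assume (H1) and (H2). If $q\not\equiv1\pmod\ell$, assume also (H3). Then:*

1. *Every irreducible $\mathrm{GL}_n(F_v)$-submodule of $\mathcal A(U^v,\bar k)_{\mathfrak m}$ is generic.*
2. *$\mathcal A(U^v,\bar k)[\mathfrak m]$ has exactly one generic constituent, which is its socle.*
3. *The Whittaker module of $\mathcal A(U^v,O)_{\mathfrak m}$ is free of rank one over $\mathbb T$, and $\mathbb T$ is a complete intersection. Moreover $\mathcal A(U^v,O)_{\mathfrak m}\cong\mathcal V\otimes_R\mathbb T$, where $\mathcal V$ is the Emerton–Helm family over the lifting ring $R$ of $\bar\rho|_{G_{F_v}}$.*

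### Previous results

Assertion (1) is Conjecture B of Clozel–Harris–Taylor [CHT], which underlies the theory of level raising in higher rank. For $n=2$ it follows from strong approximation. For $n>2$ the best results known to me are the following. Recall that $\ell$ is *banal* if $\ell\nmid|\mathrm{GL}_n(\mathbb F_q)|$.

* Thorne [Th2] used $p$-adic uniformization to prove level raising and instances of (1), for banal $\ell$ and Frobenius eigenvalues $\alpha,q\alpha,\dots,q^{n-1}\alpha$. Karnataki [Ka] extended the level-raising theorem to more general fields.
* Boyer [Bo1] proved instances in which $\bar\rho|_{G_{F_v}}$ is multiplicity free. His preprint [Bo2] treats $q\equiv1\pmod \ell$, under Taylor–Wiles hypotheses, for groups with a division algebra place.
* Yang [Ya] proved (1) for cohomologically generic $\mathfrak m$ when $\ell$ is banal, $\bar\rho(\mathrm{Frob}_v)$ is regular semisimple, and $F_v$ is a nontrivial unramified extension of $\mathbb Q_p$.

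Theorem A removes these local restrictions. It covers the whole range in which $q$ has order between $2$ and $n$ modulo $\ell$, and it allows repeated Frobenius eigenvalues for every $q$ and every $F_v$.

It does not settle Conjecture B in full. Small images, other levels away from $v$, and places where $\bar\rho$ is ramified are not treated. Boyer and Yang allow more general levels.

### Method

Patching gives a self-dual Whittaker module $W$ of rank one over a complete intersection. A local theorem, proved using cusp forms over function fields, reduces Theorem A to the freeness of $W$. Self-duality and purity then reduce freeness to a question in codimension two. For $q\equiv1$ we answer it by a first-order lifting argument. For $q\not\equiv1$ we cut the links $q\alpha\to\alpha$ between Frobenius eigenvalues, using Shimura varieties of signature $(r,n-r)$.

The use of self-duality follows Manning [Ma], and the use of patching for Ihara's lemma follows Manning–Shotton [MS]. The parity argument in §7 descends from the level-raising arguments of Ribet and Taylor. The geometric argument is related to Mazur's principle and to Boyer's work on the mirabolic subgroup.

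## 2. Local preliminaries

Put $K=F_v$ and $J=\ker(\mathrm{GL}_n(O_K)\to \mathrm{GL}_n(\mathbb F_q))$. We normalize local Langlands as $\pi\mapsto\mathrm{rec}(\pi\otimes|\det|^{(1-n)/2})$, with uniformizers corresponding to geometric Frobenius. We enlarge $O$ freely, and extend scalars to $W(\bar k)$ when an additive character is needed. MCM means maximal Cohen–Macaulay.

We use the following known facts.

**(L1)** $R$ is the completed local ring at $(\bar\rho(\mathrm{Frob}_v),1)$ of the scheme
$$\{(\Phi,\sigma)\in \mathrm{GL}_n^2:\Phi^{-1}\sigma\Phi=\sigma^q\}.$$
It is a reduced, $O$-flat complete intersection of relative dimension $n^2$ [Sh]. A point of characteristic zero is smooth exactly when it corresponds to a generic representation. The inertial type, including monodromy, is locally constant on this smooth locus [BLGGT, §1.3].

**(L2)** The functor $\pi\mapsto\pi^J$ identifies depth-zero representations with modules over the Hecke algebra of level $J$ [Da]. Complete this algebra at the maximal ideal of its centre determined by $\bar\rho$. The result $\mathcal H$ is finite over its centre $Z$. The Gelfand–Graev representation becomes $\mathcal He$ for an idempotent $e$ with $e\mathcal He=Z$, and $X\mapsto eX$ is the Whittaker functor [He]. There is a homomorphism $Z\to R$ interpolating local Langlands [HM].

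**(L3)** Transposition gives a $Z$-linear anti-involution $\iota$ of $\mathcal H$. We use it to make duals into left modules. Every simple module is then self-dual, by Gelfand–Kazhdan (see [Vi] for characteristic $\ell$). Thus, over any complete local base, each idempotent is conjugate to its image under $\iota$.

**(L4)** Let $P$ be a standard parabolic with Levi $L$. Let $W_P(X)$ be the Whittaker module of the normalized Jacquet module of $X$. It carries an action of the depth-zero Bernstein centre $Z_L$ of $L$. By second adjointness and finiteness [Da, DHKM], $W_P$ is represented by a finitely generated projective module and commutes with duality. In characteristic zero, the Jacquet module of the Gelfand–Graev representation is the Gelfand–Graev representation of $L$ [BH].

Let $A$ be a reduced noetherian flat $R$-algebra. A **family** over $A$ is an $\mathcal H\otimes_ZA$-module, finite and torsion-free over $A$, whose fibre at every minimal prime is absolutely simple and not killed by $e$.

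Choose generators $h_1,\dots,h_m$ of the $Z$-module $\mathcal H$, and put
$$\gamma=(eh_ih_je)_{i,j}\in M_m(R),\qquad V=\gamma(R^m).$$
Then $V$ is the quotient of $\mathcal He\otimes_ZR$ by its largest submodule killed by $e$. It is a family with $eV=R$, and it is the module of $J$-invariants of the family $\mathcal V$ of [EH]. The rank of $\gamma$ at a point is the dimension of the generic simple module with that central character.

If $X$ is any $\mathcal H\otimes_ZA$-module, for any $R$-algebra $A$, and $eX$ is free on one element $x_0$, then $\gamma$ factors as
$$A^m\longrightarrow X\longrightarrow A^m,\qquad (a_j)\mapsto\sum a_jh_jx_0,\qquad x\mapsto(eh_ix)_i. \tag{2.1}$$

**Theorem B.** *The cokernel of $\gamma$ is MCM over $R$. Consequently $V$ is MCM, and every family $X$ over $A$ with $eX\cong A$ is isomorphic to $V\otimes_RA$. In particular $V$ is self-dual.*

The consequence follows from (2.1): we have $V\otimes A\subset X\subset A^m$, and $X/(V\otimes A)$ is a torsion submodule of a torsion-free module. Self-duality follows by applying this to $\mathrm{Hom}_R(V,R)$.

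## 3. Proof of Theorem B

**Step 1: change of characteristic.** Put $K'=\mathbb F_q((t))$. The tame Galois groups of $K$ and $K'$ are isomorphic. Their Hecke algebras of level $J$ are isomorphic by matching the double cosets of $k_1\varpi^\mu k_2$ [Ho, Gan].

In characteristic zero this isomorphism preserves semisimple parameters. Indeed, the supercuspidal support is determined by the action of $\mathrm{GL}_n(\mathbb F_q)$ and of the double cosets of the $\varpi^\mu$, and depth-zero supercuspidals have the same parametrization for both fields. It preserves genericity, since $\pi$ is generic exactly when $\pi^J$ has a generic constituent for $\mathrm{GL}_n(\mathbb F_q)$.

It also preserves genericity modulo $\ell$, because Whittaker dimension is additive and reductions span the Grothendieck group. So we may regard $\mathcal H$ and $R$ as attached to $K'$.

**Step 2: globalization.** Fix an integral simple supercuspidal representation of $\mathrm{GL}_n(K')$. It contains an affine generic character $\chi$ of the pro-$p$ Iwahori subgroup. Its parameter $\phi$ has all slopes $1/n$, so $\bar\phi$ is irreducible on inertia. As $\ell>n$, it is irreducible on the prime-to-$\ell$ part of inertia. Every lift of $\bar\phi$ is therefore a tame twist of $\phi$.

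By Moret-Bailly [MB], there are a finite separable extension $\mathbf F/\mathbb F_q(t)$, totally split at $0$ and $\infty$, and a representation $\bar\rho':G_{\mathbf F}\to \mathrm{GL}_n(k)$ whose restrictions are $\bar\rho|_{G_K}$ above $0$ and $\bar\phi$ above $\infty$. After a further extension split at these places, $\bar\rho'$ is unramified elsewhere.

Choose $v_0\mid0$. Let $S$ consist of $v_0$ and the places above $\infty$, and let $\mathbf X$ be the affine curve obtained by removing $S$. Then $\bar\rho'$ is absolutely irreducible on the geometric fundamental group of $\mathbf X$.

Choose an idele $a$ of nonzero degree on which the central character attached to $\bar\rho'$ is trivial. Let $R_{\mathbf X}$ classify deformations of $\bar\rho'$ on $\pi_1(\mathbf X)$ that retain this property. It is finite over $O$ by de Jong's conjecture ([dJ, Theorem 3.5], [Ga]).

By Lafforgue [Laf], each of its characteristic zero points $\rho'$ comes from a cuspidal representation, compatibly with local Langlands. Moreover $\mathrm{ad}^0\rho'$ is pure of weight zero, so Deligne's theorem gives $H^1(\mathbf X,\mathrm{ad}^0\rho')=0$. Hence $R_{\mathbf X}[1/\ell]$ is étale.

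For both $\pi_1(\mathbf X)$ and $G_{K'}$, with coefficients in $\mathrm{ad}\,\bar\rho'$, we have $\dim Z^1-\dim H^2=n^2$. Restriction on $H^2$ is surjective by Poitou–Tate duality, since $S\neq\{v_0\}$. Obstruction theory therefore presents the global lifting ring over $R$ with as many relations as generators. Removing the framing and imposing the condition at $a$ gives
$$R_{\mathbf X}=R'/(f_1,\dots,f_{g+n^2}),\qquad R'=R[[x_1,\dots,x_g]].$$
So $(\lambda,f_1,\dots,f_{g+n^2})$ is a system of parameters of the Cohen–Macaulay ring $R'$. Thus $R'$ is finite free over $S'=O[[f_1,\dots,f_{g+n^2}]]$, and $R_{\mathbf X}$ is $O$-flat and reduced.

**Step 3: cusp forms.** Consider $O$-valued functions on $\mathrm{GL}_n(\mathbf F)\backslash \mathrm{GL}_n(\mathbb A_{\mathbf F})/a^{\mathbb Z}$ that are $J$-invariant at $v_0$, $\chi$-equivariant above $\infty$, and spherical elsewhere. The condition above $\infty$ forces cuspidality, with any coefficients. By Harder's theorem only finitely many double cosets support such functions.

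This space is therefore finite free and commutes with change of coefficients. Its dual is the analogous space for $\chi^{-1}$, since the stabilizers are $p$-groups. Let $Y$ be its localization at $\bar\rho'$. By Step 2, the Hecke algebra of $Y$ is $R_{\mathbf X}$, and it acts faithfully on $eY$.

The Fourier expansion of cusp forms is valid over $\bar k$. It has two consequences.

(a) Every nonzero $\mathrm{GL}_n(K')$-stable space of cusp forms has a nonzero Whittaker functional.

(b) Let $\Pi$ be a space of cusp forms, spherical outside $S$, with fixed Hecke eigenvalues there. Then $\Pi$ has at most one generic constituent as a representation of $\mathrm{GL}_n(\mathbf F_S)$.

To see (b), note that the eigenvalues determine the unramified Whittaker functions. So the restriction of the Whittaker function of $f\in\Pi$ to the mirabolic subgroup at $S$ determines $f$ on the adelic mirabolic subgroup. By weak approximation at $S$ and the Iwasawa decomposition outside $S$, it determines $f$. Thus $\Pi$ embeds in $\mathrm{Ind}_{N_S}^{\mathrm{Mir}_S}\psi$, whose $(N_S,\psi)$-coinvariants are one-dimensional.

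The $\chi$-eigenspace of an irreducible representation has dimension at most one, and is nonzero only for cuspidal, hence generic, representations. So (b), applied to the dual of $Y$, shows that $eY$ is cyclic. Being faithful, it is free of rank one over $R_{\mathbf X}$.

Now apply (2.1) to $Y$. The first map is surjective, by (a) for the dual of $Y$. The second is injective modulo $\lambda$, by (a) for $Y$. Hence $\mathrm{coker}(\gamma)\otimes_RR_{\mathbf X}$ is $O$-free.

**Step 4.** Put $Q=\mathrm{coker}(\gamma)\otimes_RR'$. The characteristic zero points of $R_{\mathbf X}$ are generic at $v_0$. By (L1), $\gamma$ has locally constant rank near them. So $Q$ is free over $S'$ after localizing at the prime $(f_1,\dots,f_{g+n^2})$.

Its quotient by this prime is $O$-free. Hence the minimal number of generators of $Q$ over $S'$ equals its generic rank. So $Q$ is $S'$-free, and $\mathrm{coker}(\gamma)$ is MCM. ∎

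## 4. The patched module

An element of order $\ell$ in $G(F^+)\subset \mathrm{GL}_n(F)$ would have an eigenvalue of degree $\ell-1>n$ over $F$. So there are none, and no auxiliary level is needed.

We apply Taylor–Wiles–Kisin patching as in [Th1, §6] and [CEGGPS, §2], with unrestricted deformations at $\Sigma\cup\{v\}$. Hypothesis (H1) gives adequacy. The local lifting rings away from $v$ are formally smooth, by (H2) and Fontaine–Laffaille theory.

Write $M_Q$ for the usual direct summand of the space of forms of level $J$ at $v$ and Taylor–Wiles level $Q$. We obtain:

* a power series ring $R_\infty$ over $R$;
* a power series ring $S_\infty$ over $O$ of the same dimension, mapping to $R_\infty$, with augmentation ideal $\mathfrak q$;
* an $\mathcal H\otimes_ZR_\infty$-module $M$, finite projective over $S_\infty[\mathrm{GL}_n(\mathbb F_q)]$.

We have $M/\mathfrak q=\mathcal A(U^v,O)^J_{\mathfrak m}$, and $R_\infty/\mathfrak q$ surjects onto $\mathbb T$. Each quotient of $M$ by a power of the maximal ideal of $R_\infty$ is, as an $\mathcal H\otimes_ZR$-module, a quotient of some $M_Q$ with framing variables adjoined.

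**Lemma 4.1.** *$M$ is a self-dual MCM family over $R_\infty$.*

*Proof.* It is MCM because it is free over $S_\infty$. By [BLGGT, Theorem 4.4.1] and descent to $G$, every component of $\operatorname{Spec}R_\infty$ contains an automorphic point of our level. Such a point is smooth, so $M$ is locally free there. By multiplicity one [Lab, Théorèmes 5.4, 5.9] and uniqueness of newvectors, the fibre is $\pi_v^J$ with $\pi_v$ generic. So $M$ is a family.

For duality, pair forms by
$$\langle f,f'\rangle=\sum_x|\Gamma_x|^{-1}f(x)f'(x^c\eta).$$
Here $x$ runs over double cosets, $\Gamma_x$ is the stabilizer, and $\eta$ is the diagonal Atkin–Lehner element at $\Sigma\cup Q$. Conjugation $x\mapsto x^c$ is transpose-inverse at split places.

The pairing is perfect, and its adjoint involution at $v$ is $\iota$. The spherical operators, the diamond operators, and the operators cutting out $M_Q$ are given by diagonal matrices, so they are self-adjoint. Thus $M_Q$ is self-dual over $O$, and hence over the group ring of diamond operators.

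Including these isomorphisms in the patching data gives $M\cong\mathrm{Hom}_{S_\infty}(M,S_\infty)$. This equals $\mathrm{Hom}_{R_\infty}(M,R_\infty)$ because $R_\infty$ is Gorenstein. ∎

Put $W=eM$. It is MCM, self-dual and of generic rank one. Our goal is the following.

**Theorem C.** *$W$ is free over $R_\infty$.*

**Lemma 4.2.** *Let $A$ be a local complete intersection with $2\in A^\times$. Let $X$ be a self-dual MCM module that is invertible in codimension at most one. Then every component of its non-invertible locus has codimension two. Also, $X$ is invertible wherever $\operatorname{Spec}A$ is regular, or is étale locally a normal crossing of two regular branches.*

*Proof.* Strictly henselize at the generic point of a component of the non-invertible locus. On the punctured spectrum, $X$ is a line bundle with trivial square, so it comes from a $\mu_2$-torsor. If the torsor extends over the closed point, the line bundle is trivial. Then $X$ is free, because it has depth at least two.

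The torsor extends in dimension at least three, by purity for complete intersections [SGA2, X.3.4]. It extends in the regular case by Zariski–Nagata purity. In the two-branch case it extends on each branch, and the gluing isomorphism extends over their regular intersection. ∎

## 5. Theorem C when $q\equiv1\pmod\ell$

Let $\mathcal C$ be the scheme of commuting pairs $(x,y)$ of $n\times n$ matrices over $\bar k$. It is irreducible of dimension $n^2+n$, by Motzkin–Taussky. The locus $\mathcal C_0$ where $y$ is nilpotent has pure dimension $n^2$, as one sees by fixing the orbit of $y$.

**Lemma 5.1.** *The singular locus of $\mathcal C$ meets $\mathcal C_0$ in codimension at least three.*

*Proof.* The tangent space at $(x,y)$ has dimension $n^2+\dim\mathrm{End}_{\bar k[x,y]}(\bar k^n)$. So the point is smooth if each generalized eigenspace of $x$ is a cyclic $\bar k[x,y]$-module or has cyclic dual. Call such $x$ good.

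Fix $y$ with $m$ Jordan blocks, and let $\mathfrak z$ be its centralizer. The quotient of $\mathfrak z$ by its radical is a product of matrix algebras of total rank $m$, so each $x\in\mathfrak z$ has $m$ eigenvalues there. The locus where these have multiplicities $a_1,\dots,a_s$ has codimension $\sum(a_j-1)$.

Decomposing into eigenspaces, it suffices to show that the bad $x$ have codimension at least $4-m$ in the irreducible variety of nilpotent elements of $\mathfrak z$. For $m=1$ there are none.

Let $v_1,\dots,v_m$ generate the blocks, in decreasing order of size. The map $v_i\mapsto v_{i+1}$ is nilpotent and good. This settles $m\geq3$.

Let $m=2$, with block sizes $a\ge b$. If $a=b$, then $x$ is good unless its nilpotent image in $M_2(\bar k)$ is zero, a condition of codimension two. If $a>b$, write
$$xv_1=\alpha v_1+\beta v_2,\qquad xv_2=y^{a-b}\beta'v_1+\alpha'v_2,$$
with coefficients in $\bar k[y]$. The module is cyclic if $\beta(0)\ne0$, and has cyclic dual if $\beta'(0)\neq0$. Again the bad locus has codimension at least two. ∎

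Let $\mathfrak n\subset R_\infty$ be generated by the $n$ non-leading coefficients of the characteristic polynomial of $y=\sigma-1$. Modulo $(\lambda,\mathfrak n^2)$, Cayley–Hamilton gives $y^{2n}=0$. Hence $\sigma^\ell=1$ and $\sigma^q=\sigma$. Therefore
$$R_\infty/(\lambda,\mathfrak n^2)=B/\mathfrak n^2,$$
where $B$ is a power series ring over a completed local ring of the commuting scheme over $k$.

Let $T_\ell$ be the Sylow $\ell$-subgroup of $(\mathbb F_q^\times)^n$, and let $t_1,\dots,t_n$ be its generators corresponding to $\sigma$. Let $I'$ be the kernel of the map from the Iwahori subgroup to $T_\ell$. Then $M^{I'}$ is free over $S_\infty[T_\ell]$.

The characteristic polynomial of $\sigma$ acts on $M^{I'}$ as $\prod(X-t_i)$, as one checks on generic fibres. The generic simple module has Iwahori-fixed vectors [CHT, Appendix B], so $W$ is an $R_\infty$-direct summand of $M^{I'}$.

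Put $y_i=t_i-1$ and $\Lambda=k[[y_1,\dots,y_n]]^{S_n}$, with maximal ideal $\mathfrak n$. Since $\ell\geq2n$, we have $k[T_\ell]/\mathfrak n^2=k[[y_1,\dots,y_n]]/\mathfrak n^2$, which is free over $\Lambda/\mathfrak n^2$. Consequently:

* $W_1=W/(\lambda,\mathfrak n^2)$ is flat over $\Lambda/\mathfrak n^2$;
* $W_0=W/(\lambda,\mathfrak n)$ is free over $S_\infty/\lambda$, hence MCM over $B_0=B/\mathfrak n$.

Localize at a prime $\mathfrak p\supset\mathfrak n$ where $B$ is regular. By dimensions, $\mathfrak n$ is generated there by a regular sequence. By flatness, a free resolution of $W_1$ over $B/\mathfrak n^2$ reduces to a free resolution of $W_0$ over $B_0$. Lifts of its differentials to $B$ have squares in $\mathfrak n^2$. So the Eisenbud operators on $\mathrm{Ext}^*_{B_0}(W_0,\kappa(\mathfrak p))$ vanish.

This Ext module is finitely generated over the ring of those operators [Gu, Ei], so it is finite-dimensional. Thus $W_0$ has finite projective dimension. Being MCM, it is free at $\mathfrak p$, say of rank $s$. (This is the weak lifting argument of [ADS].)

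To bound $s$ we use the components introduced by Taylor for Ihara avoidance. Choose distinct $\ell$-th roots of unity $\zeta_1,\dots,\zeta_n$. Let $\mathfrak n_\zeta$ be the ideal expressing that $\sigma$ has characteristic polynomial $\prod(X-\zeta_i)$.

The ring $O[T_\ell]/\mathfrak n_\zeta=O[[y_1,\dots,y_n]]/\mathfrak n_\zeta$ is $O$-free. So $W/\mathfrak n_\zeta$ is $O$-flat with reduction $W_0$, and is therefore free of rank $s$ over $R_\infty/\mathfrak n_\zeta$ at $\mathfrak p$. If $s>0$, this quotient ring has full dimension there. As $W$ has generic rank one, $s\le1$.

So $W_{\mathfrak p}$ is cyclic and faithful, hence free. By Lemma 5.1, the non-free locus of $W$ meets the special fibre in codimension at least three. It therefore has codimension at least three in $\operatorname{Spec}R_\infty$. By Lemma 4.2 it is empty. ∎

## 6. The geometric input

Assume (H3). Fix $0<r<n$, put $d=r(n-r)$, and let $P$ be the standard parabolic of type $(n-r,r)$. For a module $X$, put $X^{\rm gen}=\mathcal HeX$.

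Call a point of $\operatorname{Spec}(Z_L\otimes_ZR)$ **general** if it is unramified of characteristic zero, with Frobenius eigenvalues algebraically independent over $E$. This section proves the following.

**Proposition 6.1.** *There is an ideal $\mathfrak a\subset Z_L\otimes_ZR$, vanishing at no general point, such that*
$$\mathfrak a\,W_P(M)=\mathfrak a\,W_P(M^{\rm gen}).$$

### 6.1. Shimura varieties

Let $G_r$ be the inner form of $G$ with signature $(r,n-r)$ at one real place $\tau$, Brauer invariant $\pm r/n$ at $w$, and no other change. Its Shimura varieties $\mathrm{Sh}$ have dimension $d$. They are projective, since $F^+\ne\mathbb Q$. They are of abelian type, and their product with a suitable zero-dimensional Shimura variety is of PEL type.

For $u\in\{v,w\}$, of residue characteristic $p$, choose $\mathbb C\cong\overline{\mathbb Q}_p$ so that $\tau$ induces $u$. At infinite level at $u$ there is a Hodge–Tate map $\pi_{HT}$ to the Grassmannian $\mathcal Fl$. This parametrizes modifications $\mathcal O^n\subset\mathcal E\subset\mathcal O(\infty)^n$ of length $r$ on the Fargues–Fontaine curve (twisted by the inner form if $u=w$). Let $\mathrm{BL}:\mathcal Fl\to\mathrm{Bun}_n$ be the resulting map.

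We use the following results, with $\ell$-power torsion coefficients.

**(S1)** There is a complex $\mathcal F$ on $\mathrm{Bun}_n$ over $\overline{\mathbb F}_p$ with $R\pi_{HT*}(O/\lambda^j)=\mathrm{BL}^*\mathcal F$, compatibly with the Weil group and the Hecke operators away from $u$. Up to shift and twist, $R\Gamma(\mathrm{Sh})$ is a stalk of the Hecke transform $T_\mu\mathcal F$. This is the Igusa stack theorem [DvHKZ].

**(S2)** For $u=w$, and the appropriate sign of the invariant, the basic locus is uniformized by $G$. The basic stalk of $\mathcal F$ is the space of automorphic forms on $G$ of infinite level at $w$ [RZ, Chapter 6].

**(S3)** $\mathcal Fl$ has a basis of affinoids, stable under passage to rational subsets, whose preimages come from affinoids at finite level [Sc, CS].

**(S4)** On a Hecke eigenspace with Galois representation $\rho$, every $g\in G_{F'}$ is annihilated by the characteristic polynomial of $\rho_r(g)$. Here $\rho_r$ is a fixed Tate twist of $\wedge^r\rho$ or of its dual, according to conventions. This is the congruence relation at totally split primes [We], together with Chebotarev's theorem.

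The signs and twists in these statements will not affect the argument.

### 6.2. The place $v$

Let $H$ be $H^d(\mathrm{Sh},E/O)$ at infinite level at $v$, with any level elsewhere. Let $H^{\rm ng}$ be its largest subrepresentation with zero Whittaker module. Fix a power $\varphi=\mathrm{Frob}_v^f$ lying in $G_{F'}$.

Index the Schubert cells $C_\nu$ of $\mathcal Fl$ by the vectors $\nu\in\{0,1\}^n$ of sum $r$. The open cell $C$ corresponds to $\nu_0=(0^{n-r},1^r)$.

**Lemma 6.2.** *There is a polynomial $D\in Z_L[X]$, independent of the level, such that*
$$D(\varphi)W_P(H)\cap W_P(H^{\rm ng})=0.$$
*At an unramified point with Satake parameters $x_1,\dots,x_n$, it specializes to $\ell^b\prod_{\nu\ne\nu_0}(X-c_\nu x^{\pm f\nu})$, with constants $b,c_\nu$ and a fixed sign. Moreover, the Whittaker module of $H^i(\mathrm{Sh})$ vanishes for $i<d$.*

*Proof.* Put $\mathcal K=\mathrm{BL}^*\mathcal F$, and let $N\subset \mathrm{GL}_n(K)$ be the upper unipotent subgroup. We use the six operations of [FS, GHW]. The first step follows the computation of constant terms of Hecke transforms in [Ha].

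*Step 1: the cells.* Saturating the standard flag of $\mathcal O^n$ inside $\mathcal E$ gives, on $C_\nu$, a flag $\mathcal E_\bullet$ with graded pieces $\mathcal O(\nu_i\infty)$. Let $\mathcal B_\nu$ be the stack over $\overline{\mathbb F}_p$ of flagged bundles whose graded pieces are identified with $\mathcal O(\nu_i)$.

After choosing $\mathcal O(\infty)\cong\mathcal O(1)$, the stack $[C_\nu/N]$ is an affine space bundle over the base change of $\mathcal B_\nu$. Indeed, the modifications $\mathcal E'\subset\mathcal E$ with trivial graded pieces form a Schubert cell, and the compatible trivializations of $\mathcal E'$ form an $N$-torsor.

So $R\Gamma_c(C_\nu,\mathcal K)_N$ is a shift and twist of $R\Gamma_c(\mathcal B_\nu,\mathcal F)$. The Weil group moves the chosen isomorphism by the Lubin–Tate character. Hence $\varphi$ acts as a constant $c_\nu$ times the torus element $\nu(\varpi)^{\pm f}$.

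Next let $\psi$ be a generic character of $N$, and suppose $\nu\neq\nu_0$. Then $(\nu_i,\nu_{i+1})=(1,0)$ for some $i$. The local system defined by $\psi$ is a tensor product over the simple roots, and its $i$-th factor depends only on $\mathcal E'_{i+1}/\mathcal E'_{i-1}$.

On an affine space fibre, the indices with $(\nu_i,\nu_{i+1})=(1,0)$ give independent coordinates, and the other factors are constant. In such a coordinate the local system comes from the $K$-torsor $\mathcal{BC}(\mathcal O(1))\to\mathbb A^1$. Its compactly supported cohomology is zero, since $\mathcal{BC}(\mathcal O(1))$ is a perfectoid open disc and translations act trivially on its cohomology. Thus
$$R\Gamma_c(C_\nu,\mathcal K)_{N,\psi}=0\qquad(\nu\ne\nu_0). \tag{6.1}$$

Put $\partial=\mathcal Fl\setminus C$; it is $P$-stable. The operator $\prod_{\nu\neq\nu_0}(\varphi-c_\nu\nu(\varpi)^{\pm f})$ kills the Borel Jacquet module of $H^d(\partial,\mathcal K)$. With normalized Jacquet modules, the $c_\nu$ are constant on orbits of the Weyl group of $L$. So the product defines a polynomial over the Iwahori component of $Z_L[1/\ell]$. Extend it by zero on the other components.

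A fixed power of $\ell$ times the idempotent of that component kills every representation of $L$ with zero Borel Jacquet module. This holds because, after inverting $\ell$, the idempotent lies in the trace ideal of the projective module representing the Borel Jacquet functor. Multiplying by a large power of $\ell$, we obtain $D$ of the required form with
$$D(\varphi)W_P(H^d(\partial,\mathcal K))=0. \tag{6.2}$$

*Step 2: the open cell.* Identify $C$ with the space of $(n-r)\times r$ matrices. The centre of $L$ expands a small polydisc to exhaust $C$. By (S3), Artin vanishing [Be] and Poincaré duality,
$$H^i_c(C',\mathcal K)=0\qquad(i<d) \tag{6.3}$$
whenever $C'\subset C$ is an increasing union of rational subsets of polydiscs. Taking $C'=C$ and using (6.1) proves the last assertion of the lemma.

Let $N_0\subset N$ be the kernel of the coordinate $u_{n-r,n-r+1}$. Put $\Theta(X)=X_{N_0,\psi}$. This is an exact functor to smooth representations of $N/N_0=K$. Its $K$-coinvariants are $W_P(X)$, and $K$ acts trivially on $\Theta(X)$ if the Whittaker module of $X$ is zero. We claim that
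$$\Theta(H^d_c(C,\mathcal K))^K=0. \tag{6.4}$$

Let $z:C\to\mathbb A^1$ be the bottom left entry. The group $N$ translates $z$ by $u_{n-r,n-r+1}$. Put $\mathcal T=\Theta(Rz_!\mathcal K)$.

For $\nu_0$ the affine space fibres of Step 1 are points. By base change, $\mathcal T$ is therefore pulled back from the space $\mathcal{BC}(\mathcal O(-1)[1])$ over $\overline{\mathbb F}_p$, which parametrizes extensions of $\mathcal O(1)$ by $\mathcal O$. The complement of zero in this space is a quotient of $\operatorname{Spa}\overline{\mathbb F}_p((t^{1/p^\infty}))$ by a profinite group [FS, §II.3]. Hence on $\Omega=\mathbb A^1\setminus K$, the cohomology sheaves $\mathcal T^j$ of $\mathcal T$ are unions of finite local systems.

Let $\mathcal T^j$ be the lowest one that is nonzero on $\Omega$. On some small closed annulus in $\Omega$ it contains a nonzero constant subsheaf. The quotient has no compactly supported sections, so $\mathcal T^j$ has nonzero $H^1_c$ there. By (6.3), $j\ge d-1$.

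A section over a closed disc that is supported in $K$ has compact support. Applying (6.3) to discs, we conclude that $\mathcal T^j=0$ for $j<d-1$, and that $\mathcal T^{d-1}$ has no nonzero sections supported in $K$.

Let $h\in H^d_c(\mathbb A^1,\mathcal T)$ be $K$-invariant. It comes from a class $h_0$ on a closed disc $D_0$. Choose $t\in K$ such that $D_1=D_0+t$ is disjoint from $D_0$. Let $Y$ be the complement of the two discs.

A compactly supported section of $\mathcal T^{d-1}$ on $Y$ vanishes near infinity. It therefore vanishes on the connected set $Y\cap\Omega$, and then everywhere. So $H^{d-1}_c(Y,\mathcal T)=0$, and
$$H^d_c(D_0,\mathcal T)\oplus H^d_c(D_1,\mathcal T)\longrightarrow H^d_c(\mathbb A^1,\mathcal T)$$
is injective. It kills $(h_0,-th_0)$, so $h=0$. This proves (6.4).

*Step 3.* Consider the exact sequence
$$\Theta H^{d-1}(\partial,\mathcal K)\to\Theta H^d_c(C,\mathcal K)\to\Theta H\to\Theta H^d(\partial,\mathcal K).$$
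By (6.1), $K$ acts trivially on the outer terms. By (6.4), the first map is zero and $(\Theta H)^K$ injects into the last term, which equals $W_P(H^d(\partial,\mathcal K))$.

Now $W_P(H^{\rm ng})=\Theta(H^{\rm ng})$ lies in $(\Theta H)^K$. So the restriction map $W_P(H)\to W_P(H^d(\partial,\mathcal K))$ is injective on $W_P(H^{\rm ng})$. By (6.2) it kills $D(\varphi)W_P(H)$. ∎

### 6.3. Transfer to the definite group

Let $\mathbb T_Q$ be the Hecke algebra of $M_Q$, and $\rho_Q$ its Galois representation.

**Lemma 6.3.** *For a suitable level at $w$, the group $H^d(\mathrm{Sh},O)$ has a Hecke- and Galois-stable direct summand $H_Q$ with the following properties.*

* *$H_Q\cong M_Q^{\oplus s}$ as an $\mathcal H\otimes\mathbb T_Q$-module, for some $s>0$.*
* *The corresponding summand vanishes in all other degrees.*
* *$H_Q\cong(\rho_Q)_r\otimes_{\mathbb T_Q}H'_Q$, with $G_{F'}$ acting on the first factor and $\mathcal H$ on the second.*

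*Proof.* By (H2) and (H3), all lifts of $\bar\rho|_{G_{F_w}}$ are unramified twists of one irreducible representation. Its component in the stack of parameters is $\operatorname{Spec}O[t^{\pm1}]\times B\mathbb G_m$. The corresponding supercuspidal block of $\mathrm{GL}_n(F_w)$ is equivalent to the category of $O[t^{\pm1}]$-modules [He]. On our lattices, this equivalence gives the module of newvectors.

Use (S1) at $w$ and take the summand of $\mathcal F$ belonging to this component. It is supported on the basic stratum [FS, §IX.7], where (S2) describes it.

On this component, the vector bundle attached to $\mu$ is a sum of copies of a line bundle. By the spectral action [FS, Chapter X], $T_\mu$ is a sum of copies of an $O[t^{\pm1}]$-linear equivalence $\mathsf A$.

For a small pro-$p$ subgroup $U'\subset G_r(F_w^+)$, the functor $X\mapsto\mathsf A(X)^{U'}$ is represented by a nonzero perfect complex over $O[t^{\pm1}]$. This complex has no positive self-extensions, because it corresponds under $\mathsf A$ to a projective object. A minimal complex of positive length over a local ring has a nonzero top self-extension. So our complex is a shifted projective module.

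Now apply the Hecke idempotents defining $M_Q$. We obtain a summand of $R\Gamma(\mathrm{Sh},O)$ isomorphic to $M_Q^{\oplus s}$, placed in one degree $i$. Its Whittaker module at $v$ is nonzero, so $i\geq d$ by Lemma 6.2. The same argument for its Poincaré dual gives $i\le d$.

For the Galois action we use an argument of Nekovář [Ne]. Let $\theta$ be a Hecke eigenspace in $H_Q\otimes\overline{\mathbb Q}_\ell$, with Galois representation $\rho$. The Zariski closure $\mathsf L$ of $\rho(G_{F'})$ contains $\mathrm{SL}_n$, since $\mathrm{ad}^0\rho$ is irreducible and $\rho$ has distinct Hodge–Tate weights.

The identity (S4) holds on the Zariski closure $\mathsf G$ of the image of $\rho\oplus\theta$. It shows that $\mathsf U=\ker(\mathsf G\to\mathsf L)$ is unipotent, so $\mathsf G=\mathsf U\rtimes\mathsf L$. It also shows that every weight of $\theta|_{\mathsf L}$ is a weight of the minuscule representation $\rho_r$. So $\theta|_{\mathsf L}$ is a sum of copies of $\rho_r$.

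The centre of $\mathsf L$ therefore acts trivially on $\mathrm{Lie}\,\mathsf U$. If $\mathsf U\neq1$, this Lie algebra has a nonzero weight-zero space, so some $u\neq1$ in $\mathsf U$ commutes with a maximal torus. For general $g$ in that torus, (S4) says that $\theta(gu)$ is killed by a separable polynomial. This is impossible, so $\mathsf U=1$.

Thus the kernel of $\mathbb T_Q[G_{F'}]\to\mathrm{End}((\rho_Q)_r)$ kills the lattice $H_Q$. This map is surjective by (H3), and Morita equivalence gives the last assertion. ∎

*Proof of Proposition 6.1.* Let $\mathfrak a$ be generated by the entries of the matrix $D(\rho_r(\varphi))$, formed from the universal lift over $R$. At a general point, $\rho_r(\varphi)$ has $\binom nr$ distinct eigenvalues, while $D$ is a nonzero polynomial of degree $\binom nr-1$. So $\mathfrak a$ does not vanish there.

Apply Lemma 6.2 to $H_Q\otimes E/O$ and dualize, using (L4). For $X=H_Q^\vee$ this gives
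$$D(\varphi)W_P(X)=D(\varphi)W_P(X^{\rm gen}).$$
Apply the coordinate functionals of $(\rho_Q)_r$. We get $\mathfrak aW_P(X)=\mathfrak aW_P(X^{\rm gen})$ for $X=(H'_Q)^\vee$.

This identity passes to direct sums and quotients, and is preserved by adjoining framing variables. So it holds for $M_Q\cong M_Q^\vee$, and then for $M$ modulo every power of the maximal ideal. Krull's intersection theorem gives it for $M$. ∎

## 7. Theorem C when $q\not\equiv1\pmod\ell$

### 7.1. A model for the singularities

Fix a disjoint union of linearly oriented chains, and a dimension vector. Let $\mathcal X$ be the $O$-scheme of pairs $(N,g)$, where $N$ is a representation of this quiver and $g\in\mathrm{Aut}(N)$.

**Lemma 7.1.** *$\mathcal X$ is a flat local complete intersection. Let $\mathcal Y$ be the complement of the locus where it is smooth, or is étale locally the product of $\{cu=0\}$ with an affine space. Then $\mathcal Y$ has codimension at least two in each fibre over $O$.*

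*Proof.* Over a field there are finitely many orbits of $N$. Each contributes a stratum whose dimension is that of the acting group, which is the expected dimension. This proves the first assertion.

Write $N$ as a sum of segments $\Delta_i$. The image of $g$ in $\mathrm{End}(N)/\mathrm{rad}$ has one eigenvalue $g_i$ for each segment. At a point of codimension at most one in a fibre, at most two of these coincide. Decomposing by eigenvalues, we reduce to one or two segments.

Unless there are two linked segments, the orbit of $N$ is open and $\mathcal X$ is smooth. If they are linked, then $\mathrm{Ext}^1(N,N)$ is one-dimensional, and the orbit is locally a smooth divisor $\{c=0\}$.

The components of the equation $gN=N$ tangent to the orbit cut out a scheme smooth over the space of $N$. The remaining equation is $c(gN)=c(N)$. It has the form $cu=0$, where $u$ restricts to $(g_1/g_2)^{\pm1}-1$ on $\{c=0\}$. So $c$ and $u$ are part of a system of coordinates. ∎

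The set $\mathcal Y$ is stable under all automorphisms of $\mathcal X$. In particular it is stable under scaling $N$, and under scaling $g$ on any one chain.

### 7.2. Cuts

Let $x$ be either the closed point of $\operatorname{Spec}R_\infty$, or a closed point of $\operatorname{Spec}R_\infty[1/\ell]$ at which $\sigma=1$. Let $A$ be the completed local ring at $x$. In this subsection we write $M,W,V$ for their base changes to $A$.

Form the graph on the distinct Frobenius eigenvalues at $x$, with arrows $q\alpha\to\alpha$. A **cut** is a partition $\mathbf b=(B_1,B_2)$ of its vertices such that deleting the arrows from $B_1$ to $B_2$ leaves no cycle. Let $r$ be the total multiplicity of $B_2$.

Let $W_{\mathbf b}$ be the direct summand of the functor $W_P$ on which the two factors of $L$ have supports $B_1$ and $B_2$ at $x$. If $B_2=\emptyset$, this is the Whittaker functor.

Let $A_{\mathbf b}$ be the quotient of $A$ on which $\sigma=\exp N$, with $N$ acting between generalized eigenspaces of $\Phi$ only along the retained arrows. After rescaling $\Phi$ by powers of $q$ along each chain, $A_{\mathbf b}$ becomes a power series ring over a completed local ring of $\mathcal X$, or of its generic fibre. It is reduced and has the same dimension as $A$. So its spectrum is a union of components of $\operatorname{Spec}A$, including the unramified component.

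**Lemma 7.2.**

1. *$W_{\mathbf b}(M)$ is a self-dual MCM $A_{\mathbf b}$-module of generic rank one.*
2. *If $W$ is free at a characteristic zero prime of $A_{\mathbf b}$, then $W_{\mathbf b}(M)$ is free over $A_{\mathbf b}$ there.*
3. *If $W_{\mathbf b}(M)$ is free over $A_{\mathbf b}$, then $W$ is free over $A$.*
4. *The non-free locus of $W_{\mathbf b}(M)$ is a union of codimension-two irreducible components of the preimage of $\mathcal Y$.*

*Proof.* (1) By (L4), the functor $W_{\mathbf b}$ is a finite sum of functors $X\mapsto e_iX$, for idempotents $e_i\in\mathcal H\otimes_ZA$. So $W_{\mathbf b}(M)$ is MCM, and it is self-dual by (L3).

Consider a generic fibre $\pi$ of $M$. A supercuspidal parameter with unramified reduction is either an unramified character, or its reduction contains a full cycle. Neither $B_i$ contains a full cycle. So $W_{\mathbf b}(\pi)\neq0$ forces $\pi$ to be a product of unramified twists of Steinberg representations.

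For such $\pi$, the geometric lemma shows that $W_{\mathbf b}(\pi)$ is a line if the monodromy vanishes on the deleted arrows, and is zero otherwise. This identifies the support and the rank. Duality over $A$ and over $A_{\mathbf b}$ agree, since both rings are Gorenstein of the same dimension.

(2) At such a prime, Theorem B shows that $M$ is a quotient of $\mathcal He\otimes_ZA$. By (L4), $W_{\mathbf b}(M)$ is then a quotient of the $\mathbf b$-part of $Z_L\otimes_ZA$. That part is cyclic over $A$, because the two supports are disjoint. Now use (1).

(3) We may assume $0<r<n$. Identify $W_{\mathbf b}(M)$ with $A_{\mathbf b}$, so that $W_{\mathbf b}(M^{\rm gen})$ is an ideal $I$. The ideal $\mathfrak a$ of Proposition 6.1 acts through an ideal $\bar{\mathfrak a}$ of $A_{\mathbf b}$. This is nonzero, since the generic point of the unramified component is general. We have $\bar{\mathfrak a}=\bar{\mathfrak a}I$, so $I=A_{\mathbf b}$ by Nakayama's lemma.

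Hence some map $\mathcal He\otimes_ZA\to M$ is surjective on $W_{\mathbf b}$. As $M$ is a family, it has no nonzero submodule killed by $e$. So the map factors as $f:V\to M$. Since $W_{\mathbf b}(V)$ is torsion-free with the same generic ranks, $W_{\mathbf b}(f)$ is an isomorphism. By (L3), the same holds for the dual map $f^\vee$. The composite
$$V\xrightarrow{f}M\cong M^\vee\xrightarrow{f^\vee}V^\vee\cong V$$
is multiplication by an element of $A$. This element acts invertibly on $W_{\mathbf b}(V)\neq0$, so it is a unit. Thus $V$ is a direct summand of $M$, and comparing ranks gives $M\cong V$.

(4) By Lemmas 4.2 and 7.1, it suffices to prove freeness in codimension one. At regular points this is automatic. The other codimension-one points have characteristic zero, so by (2) it suffices to show that $W$ is free there.

At such a point exactly two segments are linked. By the proof of Lemma 7.1, the completed strict henselizations of $A$ and $A_{\mathbf b}$ are both $A'=\kappa[[c,u]]/(cu)$.

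By [Ze], a lattice in the generic fibre on the branch $c=0$ has reduction of length two. Its constituents are a generic $\pi_0$ and a non-generic $\pi_1$. On the branch $u=0$ the reduction is $\pi_0$.

For a self-dual family $X$ over $A'$, put $X_1=X[c]$ and $X^1=X/X[u]$. These are mutually dual lattices on the branch $c=0$, with $X_1\subset X^1$. The quotient $X^1/X_1$ is also a quotient of a lattice on the other branch, so all its constituents are $\pi_0$.

The torsion-free module $eX$ is either $A'$ or $\kappa[[u]]\oplus\kappa[[c]]$. Accordingly $[X^1:X_1]$ is $[\pi_0]$ or $0$.

For any lattice $\mathcal L$ on the first branch and any nonzero invariant pairing, write
$$[\mathcal L^\vee:\mathcal L]=a[\pi_0]+b[\pi_1].$$
Changing $\mathcal L$ changes $a$ and $b$ by even integers, because $\pi_0$ and $\pi_1$ are self-dual. The pairing is unique up to a scalar, and rescaling it changes $a$ and $b$ by the same amount. So the parity of $a-b$ is an invariant.

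This parity is odd for $V$, by Theorem B. It is therefore odd for $M$, and $eM\cong A'$. ∎

### 7.3. End of the proof

Suppose $W$ is not free.

**First, there is an unramified non-free point of characteristic zero.** Take $x$ to be the closed point. Let $B_2$ contain one vertex from each cycle. As $q\not\equiv1$, this is a cut.

By Lemma 7.2(3) and (4), the non-free locus of $W_{\mathbf b}(M)$ contains a codimension-two component $\mathcal Y_0$ of the preimage of $\mathcal Y$. By Lemma 7.1, $\mathcal Y_0$ is not contained in the special fibre.

Choose a point $(\Phi,N)$ of $\mathcal Y_0$, with values in a finite extension $O'$ of $O$, lying on no other component of that preimage. Keep the extra coordinates fixed. The family $(\Phi,sN)$ over $\operatorname{Spec}O'\langle s\rangle$ is irreducible and lies in the preimage of $\mathcal Y$. So it lies in $\mathcal Y_0$. By Lemma 7.2(2), $W$ is not free at the unramified point $(\Phi,0)$.

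**Second, no such point exists.** Among the unramified closed points of $\operatorname{Spec}R_\infty[1/\ell]$ where $W$ is not free, choose $x$ minimizing
$$\delta(x)=\#\{(i,j):\alpha_i=q\alpha_j\},$$
where $\alpha_1,\dots,\alpha_n$ are the Frobenius eigenvalues. If $\delta(x)=0$, then $x$ is a smooth point and $W$ is free there. So there are eigenvalues $\beta$ and $q\beta$.

Let $B_2$ consist of the eigenvalues of the form $q^{-i}\beta$ with $i\geq0$. This cut deletes only the arrow $q\beta\to\beta$, and $B_2$ is a union of chains of the resulting quiver. By Lemma 7.2(3), $W_{\mathbf b}(M)$ is not free at $x$.

Scaling $\Phi$ by $1+t$ on its $B_2$-part splits off a formal line from $\operatorname{Spec}A_{\mathbf b}$, and preserves $\mathcal Y$. By Lemma 7.2(4), the non-free locus contains this line through $x$. By Lemma 7.2(2), $W$ is not free at the generic point of the line.

That point is unramified and has smaller $\delta$. Since $R_\infty[1/\ell]$ is Jacobson, the closure of its image contains a closed point with the same value of $\delta$. This contradicts minimality, and Theorem C is proved. ∎

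## 8. Proof of Theorem A

By Theorems B and C, we have $M\cong V\otimes_RR_\infty$, and $R_\infty\cong W$ is finite free over $S_\infty$. So $R_\infty/\mathfrak q$ is a complete intersection. It acts freely on $W/\mathfrak q$, so it equals $\mathbb T$.

Every lift of $\bar\rho|_{G_{F_v}}$ is tame, so $\mathcal A(U^v,O)_{\mathfrak m}$ has depth zero. Its module of $J$-invariants is $M/\mathfrak q=V\otimes_R\mathbb T$. This proves (3).

By Theorem B, the exact sequence
$$0\to M\xrightarrow{\,x\mapsto(eh_ix)\,}W^m\to\mathrm{coker}(\gamma)\otimes_RR_\infty\to0$$
consists of MCM modules, hence of free $S_\infty$-modules. It remains exact modulo $(\mathfrak q,\lambda)$ and after extending scalars to $\bar k$. So no nonzero submodule of $\mathcal A(U^v,\bar k)_{\mathfrak m}^J$ is killed by $e$. This proves (1).

Finally, the Whittaker module of $\mathcal A(U^v,\bar k)[\mathfrak m]$ is the socle of the Gorenstein ring $\mathbb T\otimes_O\bar k$, so it is one-dimensional. Together with (1), this proves (2). ∎
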